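\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\W}{\mathcal{W}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Y}{\mathcal{Y}}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[Willmore surfaces below $8\pi$]{Superpolynomially Many Willmore Surfaces\\ with Energy below $8\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the stationary points of the Willmore flow in $\R^3$ whose energy is less than $8\pi$. We show that the number of such surfaces of genus $g$, counted up to M\"obius transformations, exceeds any given power of $g$ for every sufficiently large $g$. The examples come from embedded minimal surfaces in $\Sph^3$. They are doublings of the equator along arbitrarily many parallel circles, and the numbers of necks on the circles can be prescribed independently within an open cone. As an application we solve the conformally constrained Willmore problem in superpolynomially many conformal classes of each large genus.
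\end{abstract}
\maketitle

\section{Introduction}

The \emph{Willmore energy} of an immersion $f\colon\Sigma\to\R^3$ of a closed surface is
\[
\W(f)=\frac14\int_\Sigma|\vec H|^2\,d\mu .
\]
Its critical points, the \emph{Willmore surfaces}, are the stationary solutions of the Willmore flow, and hence its possible smooth limits. The stereographic image of a minimal surface in $\Sph^3$ is a Willmore surface whose energy is the area of that minimal surface.

Much of the theory takes place below the level $8\pi$, where all immersions are embeddings \cite{LY}. In this range the only Willmore spheres are round \cite{Bry}, and the flow of spheres converges to them \cite{KS3}. Dall'Acqua, M\"uller, Sch\"atzle and Spener \cite{DMSS} proved the corresponding result for tori of revolution. They identify the limit by a gap theorem, which says that the Clifford torus is the only Willmore torus of revolution in this range. They also suggest that $8\pi$ may be a universal threshold for all genera.

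One is thus led to ask how many stationary points lie below $8\pi$ in higher genus. The Lawson surfaces $\xi_{g,1}$ provide one in each genus \cite{Law,Kus}, and a recent preprint of Heller and Heller \cite{HH} shows that they minimize $\W$ for large $g$.

\begin{definition}
Let $N(g)\in\mathbb N\cup\{\infty\}$ be the number of closed Willmore surfaces of genus $g$ in $\R^3$ with $\W<8\pi$, counted up to M\"obius transformations and reparametrizations.
\end{definition}

Karpukhin, Kusner, McGrath and Stern \cite{KKMS} constructed at least $\lfloor\frac{g-1}4\rfloor+1$ minimal surfaces of genus $g$ and area below $8\pi$ by equivariant eigenvalue optimization. Their surfaces are told apart by the topological type of a group action. All lower bounds for $N(g)$ that we have found in the literature are polynomial. Our main result shows that no polynomial gives the true order.

\begin{theorem}\label{thm:main}
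For every $p>0$ one has
\[
\lim_{g\to\infty}\frac{N(g)}{g^p}=\infty .
\]
The same holds if one counts only embedded minimal surfaces in $\Sph^3$ of genus $g$ and area less than $8\pi$, and identifies any two that are conformally diffeomorphic.
\end{theorem}

The limit is taken over all genera. Theorem \ref{thm:main} follows from an existence result with arbitrarily many free integer parameters.

\begin{theorem}\label{thm:exist}
For each $K\ge2$ there are $n_0\in\mathbb N$ and a nonempty open subset $U$ of the simplex $\{w\in(0,1)^K:\sum w_j=1\}$ with the following property. Let $m\in\mathbb N^K$ satisfy $n:=\sum m_j\ge n_0$ and $m/n\in U$. Then there is an embedded minimal surface $\Sigma_m\subset\Sph^3$ of genus $n-1$ and area less than $8\pi$. It is conformal to the double of the complement of $n$ small round discs in $\Sph^2$. These discs lie near $K$ parallel circles, with $m_j$ of them near the $j$-th circle.
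\end{theorem}

Doublings of the equator along parallel circles were first constructed by Kapouleas \cite{Kap} and by Kapouleas and McGrath \cite{KM1,KM2}. The idea of modelling a doubling on a singular solution of $(\Delta+2)\varphi=0$ is theirs, and so is the balancing condition for the circles. Their examples are invariant under a rotation of large order. Such a symmetry forces the $m_j$ to have a large common divisor, which restricts both the genus and the number of choices.

We keep only two reflections. The circles are then free to bend, and the configurations become saddle points with many unstable directions. We show that the linearized problem for bending is governed by a Schr\"odinger operator on the line with $K$ point interactions. Resonances of this operator can be avoided for every $K$ by adding circles one at a time near a pole. As in the work of Traizet \cite{Tra}, a nondegenerate balanced configuration then gives a minimal surface.

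For this last step we use harmonic maps of perforated spheres instead of a gluing construction. This is related to the conformal viewpoint of \cite{KKMS}. An electrostatic energy for the necks of doublings also appears in the work of Chu and Stern \cite{CS}. Our argument gives no explicit rate in Theorem \ref{thm:main}, and we do not know whether $N(g)$ grows exponentially.

The surfaces $\Sigma_m$ also have a minimizing property. Each of them has the least Willmore energy in its conformal class, in every codimension.

Section \ref{sec:prelim} collects facts on harmonic maps and perforated spheres. Section \ref{sec:red} reduces the construction to an explicit function of the positions and sizes of the necks. In Section \ref{sec:circles} we find its critical points and prove the two theorems. Section \ref{sec:app} contains the application.

\section{Geometric preliminaries}\label{sec:prelim}

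\subsection{Harmonic maps and doubles}
We use the following standard results.
\begin{enumerate}
\item[(F1)] There is $\varepsilon_0>0$ such that the following holds on the unit disc $B_1$. If $u\in H^1(B_1,\Sph^3)$ solves $\Delta u+|\nabla u|^2u=f$ weakly and $\|\nabla u\|_{L^2}+\|f\|_{L^\infty}\le\varepsilon_0$, then $|\nabla u|\le1$ on $B_{1/2}$. Weakly harmonic maps of surfaces are smooth. See \cite{Hel,ST}.
\item[(F2)] A nonconstant weakly conformal harmonic map from a closed connected surface to $\Sph^3$ with area less than $8\pi$ is a minimal embedding. Indeed, a branch point or a double point has density at least two; see \cite{LY}.
\item[(F3)] A conformal or anticonformal diffeomorphism between two domains in $\Sph^2$, each bounded by finitely many disjoint circles, is a M\"obius transformation (Koebe; see \cite{HS}). A closed Riemann surface of genus $g\ge2$ has at most $168g$ conformal or anticonformal automorphisms (Hurwitz).
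\end{enumerate}

Let $\Omega\subset\Sph^2$ be the complement of $n$ disjoint closed round discs. Its double $\Sigma$ has genus $n-1$. We put
\[
\mathcal A(\Omega)=\{u=(v,\varphi)\in H^1(\Omega,\R^3)\times H_0^1(\Omega):|u|=1\}.
\]
Each $u\in\mathcal A(\Omega)$ is extended to $\Sigma$ by using $(v,-\varphi)$ on the second copy of $\Omega$.

\begin{lemma}\label{lem:hopf}
Suppose that $u$ is critical for $\int_\Omega|\nabla u|^2$ in $\mathcal A(\Omega)$. Suppose also that $\int_{\Phi_\varepsilon(\Omega)}|\nabla(u\circ\Phi_\varepsilon^{-1})|^2$ is stationary at $\varepsilon=0$ for every smooth flow $\Phi_\varepsilon$ that keeps the boundary circles round. Then $u\colon\Sigma\to\Sph^3$ is harmonic and weakly conformal, with area $\int_\Omega|\nabla u|^2$.
\end{lemma}

\begin{proof}
The extension is weakly harmonic by symmetry, hence smooth. Choose a stereographic coordinate $z$ with $\infty\in\Omega$. The function $\Psi=u_z\cdot u_z$ is holomorphic and is $O(|z|^{-4})$ at infinity.

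Write a boundary circle as $|\zeta|=r$, where $\zeta=z-z_0$. On it $\partial_rv=0$ and $\varphi=0$, so $\zeta^2\Psi$ is real. Near the circle we therefore have
\[
\zeta^2\Psi=\sum_{k\in\mathbb Z}a_k(\zeta/r)^k,\qquad a_{-k}=\overline{a_k}.
\]
The variation of the energy along a vector field $Z$ is a nonzero multiple of $\mathrm{Re}\int_\Omega\Psi\,\partial_{\bar z}Z$, and hence of $\mathrm{Im}\int_{\partial\Omega}\Psi Z\,dz$. Take $Z=1$, $i$ or $\zeta$ near our circle, cut off before reaching the others. This gives $a_0=a_{\pm1}=0$.

It follows that $\Psi=\Xi''$ for a single-valued holomorphic function $\Xi$ on $\Omega$ that vanishes at infinity. Near the circle,
\[
\zeta\Xi'-\Xi=\mathrm{const}+\sum_{|k|\ge2}\frac{a_k}k(\zeta/r)^k ,
\]
and the sum is purely imaginary for $|\zeta|=r$. So $f=\mathrm{Re}\,\Xi$ satisfies $r\partial_rf=f-f_0$ on the circle. The constant $f_0$ is the mean of $f$, because $f$ has zero flux. Thus
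\[
\int_\Omega|\nabla f|^2=-\sum_{\text{circles}}\frac1r\int(f-f_0)^2\le0 ,
\]
and $\Psi=0$.
\end{proof}

\subsection{Notation}
We write $x$ for the position vector of $\Sph^2$ and put
\begin{equation}\label{eq:G}
G(x,x')=-\tfrac12\,(x\cdot x')\log(1-x\cdot x')-\tfrac12 .
\end{equation}
A direct computation gives
\begin{equation}\label{eq:green}
(-\Delta-2)G(\cdot,x')=2\pi\delta_{x'}-\tfrac32\,x\cdot x',\qquad\int_{\Sph^2}G(\cdot,x')=-\pi .
\end{equation}
At a small distance $r$ from the pole, $G=-\log r+c_0+O(r^2|\log r|)$, where $c_0=\frac12(\log2-1)$.

Fix $\Lambda>1$. Let $n$ be large, let $L\in[n/\Lambda,\Lambda n]$, and set $\delta=e^{-L}$.

\begin{definition}
The set $\Y_\Lambda$ consists of all $y=(p,\rho,t)\in(\Sph^2)^n\times\R^n\times\R$ with
\[
\mathrm{dist}(p_i,p_k)>\frac1{\Lambda n}\quad(i\ne k),\qquad\frac1\Lambda<\frac{\rho_i}\delta<\Lambda,\qquad\frac{|t|}\delta<\Lambda n,
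\]
such that some three of the $p_i$ have determinant greater than $1/\Lambda$. We put $\Omega(y)=\Sph^2\setminus\bigcup_i\overline{B_{\rho_i}(p_i)}$.
\end{definition}

Distances and derivatives in $y$ always refer to the variables $(p,\rho/\delta,t/\delta)$. Constants $c,C>0$ do not depend on $n$. We write $O_*(a)$ for a quantity bounded by $n^Ca$. Since $\delta$ is exponentially small, powers of $n$ will be harmless. All estimates below hold on $\Y_{2\Lambda}$ as well.

\subsection{Functions on perforated spheres}
For $f\in H^1(\Omega)$ let $\bar f$ be its harmonic extension into the discs, and put $\|f\|=\|\bar f\|_{H^1(\Sph^2)}$. Compare Fourier series on each disc and on the surrounding annulus of conformal ratio two. This gives
\begin{equation}\label{eq:ext}
\int_{\Sph^2}|\nabla\bar f|^2\le\frac83\int_\Omega|\nabla f|^2 .
\end{equation}
We also use the standard trace inequality
\begin{equation}\label{eq:trace}
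\Big(\frac1r\int_{\partial B_r(p)}f^4\Big)^{1/4}\le C|\log r|^{1/2}\|f\|_{H^1(\Sph^2)},\qquad0<r<\tfrac12 .
\end{equation}
In particular $\int_{\partial\Omega}|f|=O_*(\delta)\|f\|$. Define
\[
Q(f)=\int_\Omega\big(|\nabla f|^2-2|f|^2\big)+\Big|\int_\Omega f\Big|^2 .
\]
Let $Q_0$ be the same form with $\Sph^2$ in place of $\Omega$, and let $\nu_i$ be the uniform probability measure on $\partial B_{\rho_i}(p_i)$. We call $f$ \emph{reduced} if $\bar f$ is $L^2$-orthogonal to the linear functions.

\begin{lemma}\label{lem:Q}
For large $n$ the following statements hold.
\begin{enumerate}
\item $Q(f)\ge c\|f\|^2$ for all reduced $f$.
\item If $f\in H^1(\Sph^2)$ and $\int f\,d\nu_i=0$ for all $i$, then $Q_0(f)\ge n^{-C}\|f\|_{H^1}^2$. In particular $Q(f)\ge n^{-C}\|f\|^2$ on $H_0^1(\Omega)$.
\item There is a map $X\colon\Omega\to\R^3$ with $|X-x|\le C\delta$, $|X|^2=1+O(\delta^2)$ and $\|X-x\|=O_*(\delta)$, such that for all $f\in H^1(\Omega)$ and $k=1,2,3$
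\[
Q(X_k,f)=O_*(\delta^2)\|f\|,\qquad Q(X)=-2\pi\sum_i\rho_i^2+O_*(\delta^3).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $f_0$ be the mean of $\bar f$. The eigenvalue of $\Sph^2$ that follows $0$ and $2$ is $6$. So \eqref{eq:ext} gives $\int\bar f^2\le4\pi f_0^2+\frac49\int_\Omega|\nabla f|^2$. Therefore
\[
Q(f)\ge\tfrac19\int_\Omega|\nabla f|^2+(16\pi^2-8\pi)f_0^2-O_*(\delta)\|f\|^2 .
\]

(2) Write $f=b\cdot x+f^\perp$ with $f^\perp$ orthogonal to the linear functions. Then $Q_0(f)\ge c\|f^\perp\|_{H^1}^2$. By \eqref{eq:trace}, $|b\cdot p_i|\le C\sqrt n\,\|f^\perp\|_{H^1}$ for all $i$. The determinant condition then bounds $|b|$.

(3) Let $\zeta$ be a stereographic coordinate centred at $p_i$ and isometric there. The $i$-th disc is $\{|\zeta|\le r_i\}$ with $r_i=2\tan(\rho_i/2)$. Put $\ell=dx|_{\zeta=0}$ and $\xi=r_i^2|\zeta|^{-2}\ell(\zeta)$. Cut $\xi$ off at distance $c/n$ from $p_i$. Do this for every $i$, and set $X=x+\xi$. The first three estimates are immediate; the second uses $p_i\cdot\ell(\zeta)=0$.

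On $\partial\Omega$ we have $\partial_rX=O(\delta)$. Both $\xi$ and $\Delta\xi$ are $O_*(\delta^2)$ in $L^2(\Omega)$, and $\int_\Omega X=O_*(\delta^2)$. Integration by parts gives the bound on $Q(X_k,f)$.

Finally $|\nabla x|^2=2|x|^2$ and $|\ell|^2=2$. Up to errors $O_*(\delta^3)$ we get $Q(x)=0$, $Q(\xi)=\sum2\pi r_i^2$, and
\[
2Q(x,\xi)=-2\int_{\partial\Omega}\partial_rx\cdot\xi=-\sum4\pi r_i^2.\qedhere
\]
\end{proof}

Since $\bar X$ is uniformly close to $x$, every $v\in H^1(\Omega,\R^3)$ has a unique decomposition
\begin{equation}\label{eq:dec}
v=AX+f,\qquad A\in\R^{3\times3},\quad f\text{ reduced},\quad|A|\le C\|\bar v\|_{L^2}.
\end{equation}

\section{From necks to minimal surfaces}\label{sec:red}

For $p\in(\Sph^2)^n$, $\sigma\in(0,\infty)^n$ and $b\in\R^3$ we define the \emph{neck energy}
\begin{equation}\label{eq:F}
\F_L(p,\sigma,b)=\sum_{i\ne k}\sigma_i\sigma_kG(p_i,p_k)+\sum_i\sigma_i^2\Big(L+\log\frac{\sqrt8}{\sigma_i}\Big)+2b\cdot\sum_i\sigma_ip_i .
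\end{equation}
One should think of $\delta\sigma_i$ as the waist radius of a catenoid at $p_i$. Given auxiliary variables $h=(h_0,\dots,h_n)$, we define $y=(p,\rho,t)$ by
\begin{equation}\label{eq:change}
\rho_i=\tfrac12\delta\sigma_ie^{h_i},\qquad t=\delta\Big(\pi\sum_i\sigma_i+h_0\Big).
\end{equation}
The aim of this section is the following result, which assumes no symmetry.

\begin{prop}[Reduction]\label{prop:red}
For large $n$ there is a $C^1$ function $\mathcal R$ on $\Y_\Lambda$, invariant under $O(3)$ and under relabelling, with $|\mathcal R|+|\nabla\mathcal R|=O_*(\delta^{1/2})$ and with the following property. At every critical point $(p,\sigma,b,h)$ of
\begin{equation}\label{eq:H}
\mathcal H=-2\pi\F_L(p,\sigma,b)-\pi\sum_{i=1}^n\sigma_i^2\big(e^{2h_i}-1-2h_i\big)-\frac{h_0^2}{2\pi-1}+\mathcal R(y),
\end{equation}
the double of $\Omega(y)$ has a nonconstant weakly conformal harmonic map to $\Sph^3$ of area $8\pi+\delta^2\mathcal H$.
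\end{prop}

\subsection{A penalized Dirichlet energy}
For $u=(v,\varphi)\in\mathcal A(\Omega(y))$ set
\[
E_y(u)=\int_\Omega|\nabla u|^2+\Big|\int_\Omega v\Big|^2+\Big(\int_\Omega\varphi-t\Big)^2,\qquad\E(y)=\min_uE_y(u).
\]
The minimum is attained by the direct method. The group $O(3)$ acts on $v$ and preserves $E_y$. Since $|u|=1$,
\begin{equation}\label{eq:split}
E_y(u)=2|\Omega|+Q(v)+J(\varphi),\qquad J(\varphi):=Q_0(\varphi)-2t\int_{\Sph^2}\varphi+t^2 .
\end{equation}
For $\tau\in\R^n$ and $\hat b\in\R^3$ put
\begin{multline*}
\mathcal J(y,\tau,\hat b)=-\frac{(t-\pi\sum\tau_i)^2}{2\pi-1}\\
-2\pi\Big(\sum_{i\ne k}\tau_i\tau_kG(p_i,p_k)+\sum_i\tau_i^2(c_0-\log\rho_i)+2\hat b\cdot\sum_i\tau_ip_i\Big).
\end{multline*}

\begin{lemma}\label{lem:J}
The function $\mathcal J(y,\cdot,\cdot)$ has exactly one critical point. Its critical value $J_*(y)$ is smooth in $y$ and satisfies $|D^2J_*|=O_*(\delta^2)$. Moreover $J\ge J_*-O_*(\delta^3)$ on $H_0^1(\Omega)$, and there is $\varphi_*\in H_0^1(\Omega)$ with
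\[
\|\varphi_*\|+\sup|\varphi_*|=O_*(\delta),\qquad J(\varphi_*)=J_*+O_*(\delta^3).
\]
\end{lemma}

\begin{proof}
Put $G_i=\int G(\cdot,x')\,d\nu_i(x')$ and $\tilde p_i=\int x\,d\nu_i$. Let $\tilde{\mathcal J}$ be obtained from $\mathcal J$ by replacing the bracket with
\[
\sum_{i,k}\tau_i\tau_k\int G_i\,d\nu_k+2\hat b\cdot\sum_i\tau_i\tilde p_i .
\]
The coefficients of $\mathcal J$ and $\tilde{\mathcal J}$ differ by $O_*(\delta)$.

The functional $J(\varphi)+4\pi\sum\tau_i\int\varphi\,d\nu_i$ is convex on $H^1(\Sph^2)$. It has a minimizer exactly when $\sum\tau_i\tilde p_i=0$. By \eqref{eq:green} its minimizers are then
\begin{equation}\label{eq:phi}
\varphi=\frac{t-\pi\sum\tau_i}{4\pi-2}-\sum_i\tau_iG_i-\hat b\cdot x,\qquad\hat b\in\R^3,
\end{equation}
and its minimum is $\tilde{\mathcal J}$.

Take $t=0$ and test with a sum of disjoint bump functions equal to $-n^{-C}\tau_i$ on the $i$-th disc. This shows that the quadratic part of $\tilde{\mathcal J}$ is at most $-n^{-C}|\tau|^2$ on $\{\sum\tau_i\tilde p_i=0\}$. The map $\tau\mapsto\sum\tau_i\tilde p_i$ has a bounded right inverse. Hence the Hessian of $\tilde{\mathcal J}$ in $(\tau,\hat b)$ has an inverse of norm $O_*(1)$, and so does that of $\mathcal J$. Both critical points are therefore $O_*(\delta)$, and the critical values differ by $O_*(\delta^3)$. The bound on $D^2J_*$ follows too, because the coefficients have $y$-derivatives $O_*(1)$.

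At the critical point of $\tilde{\mathcal J}$, the function \eqref{eq:phi} satisfies $\int\varphi\,d\nu_i=0$ for all $i$. So it minimizes $J$ under these constraints, with value $\tilde{\mathcal J}$. This gives the lower bound on $H_0^1(\Omega)$.

Each $G_i$ is $O(n)$ on $\Sph^2$ and has oscillation $O_*(\delta)$ on each disc. On its own disc this holds because $G_i$ is there a smooth radial solution of $(\Delta+2)G_i=\frac32x\cdot\tilde p_i$. Hence $|\varphi|\le\eta$ on all the discs, for some $\eta=O_*(\delta^2)$. Put $\varphi_*=\operatorname{sign}(\varphi)(|\varphi|-\eta)_+$. This truncation does not increase the Dirichlet integral, and it changes the other terms of $J$ by $O_*(\delta^3)$.
\end{proof}

Define
\[
\M(y)=8\pi-4\pi\sum_i\rho_i^2+J_*(y).
\]
We call a minimizer of $E_y$ \emph{normalized} if $\int_{\Sph^2}\bar v\otimes x$ is symmetric and positive semidefinite. By polar decomposition this can be arranged with the action of $O(3)$.

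\begin{lemma}\label{lem:exp}
We have $\E=\M+O_*(\delta^3)$. Every normalized minimizer satisfies $\|u-(x,0)\|=O_*(\delta)$.
\end{lemma}

\begin{proof}
Let $Y=(X,\varphi_*)$. Then $|Y|^2=1+O_*(\delta^2)$, and $|\nabla Y|^2-2|Y|^2$ is $O_*(\delta)$ in $L^1$. Therefore
\[
\int_\Omega\Big|\nabla\frac Y{|Y|}\Big|^2\le\int_\Omega\frac{|\nabla Y|^2}{|Y|^2}=2|\Omega|+\int_\Omega\big(|\nabla Y|^2-2|Y|^2\big)+O_*(\delta^3).
\]
The normalization changes the penalty terms by $O_*(\delta^3)$. So $\E\le\M+O_*(\delta^3)$.

Now let $u$ be a normalized minimizer, and decompose $v$ as in \eqref{eq:dec}. Lemma \ref{lem:Q} gives
\[
Q(v)\ge Q(AX)+c\|f\|^2-O_*(\delta^4),\qquad J(\varphi)\ge n^{-C}\|\varphi\|^2-O_*(\delta^2),
\]
and $Q(AX)=O_*(\delta^2)$. The upper bound and \eqref{eq:split} then imply $\|f\|+\|\varphi\|=O_*(\delta)$.

Since $|v|^2=1-\varphi^2$, we obtain $A^TA=I+O_*(\delta)$. The normalization gives $A=I+O_*(\delta)$. Hence $Q(v)\ge Q(X)-O_*(\delta^3)$, and Lemma \ref{lem:J} gives the lower bound on $\E$.
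\end{proof}

\subsection{Uniqueness and dependence on the parameters}
A minimizer $u$ solves
\begin{equation}\label{eq:EL}
-\Delta u+\mu=Vu,\qquad\mu=\Big(\int_\Omega v,\ \int_\Omega\varphi-t\Big),\qquad V=|\nabla u|^2+\mu\cdot u,
\end{equation}
with the Neumann condition for $v$. By Lemma \ref{lem:exp}, $\mu=O_*(\delta)$.

\begin{lemma}\label{lem:unique}
For all $f\in H^1(\Omega)$,
\begin{equation}\label{eq:V}
\int_\Omega|V-2|\,f^2=O_*(\delta^{1/2})\|f\|^2 .
\end{equation}
The normalized minimizer is unique.
\end{lemma}

\begin{proof}
Let $d(x)=\min\{n^{-2},\min_i\mathrm{dist}(x,p_i)\}$. For $x\in\Omega$ consider the disc of radius $d(x)/5$ about $x$. If it meets $\partial\Omega$, extend $u$ to it by reflection. By Lemma \ref{lem:exp} the energy on this disc is at most $Cn^{-4}+O_*(\delta^2)$. After rescaling, (F1) gives $|\nabla u|\le C/d$.

Thus $d^2|V-2|\le C$. We also have $\int_\Omega|V-2|=O_*(\delta)$. Integrating \eqref{eq:trace} in the radius gives $\int_\Omega f^4d^{-2}=O_*(1)\|f\|^4$. Now \eqref{eq:V} follows from
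\[
\int_\Omega|V-2|f^2\le\Big(\int_\Omega d^2|V-2|^2\Big)^{1/2}\Big(\int_\Omega f^4d^{-2}\Big)^{1/2}.
\]

Let $u$ and $u+\eta$ be normalized minimizers, with $\eta=(\eta',\eta_4)$. By \eqref{eq:EL} and $2u\cdot\eta=-|\eta|^2$,
\begin{equation}\label{eq:diff}
0=E_y(u+\eta)-E_y(u)=Q(\eta)-\int_\Omega(V-2)|\eta|^2 .
\end{equation}
Write $\eta'=BX+f$ as in \eqref{eq:dec}. By the normalization, the skew part of $B$ is $O_*(\delta)\|\eta\|$. The identity $(2u+\eta)\cdot\eta=0$ shows that $x\cdot\eta'$ is $O_*(\delta)\|\eta\|$ in $L^1$. This controls the symmetric part, and we obtain $|B|\le C\|f\|+O_*(\delta)\|\eta\|$.

Lemma \ref{lem:Q} now gives $Q(\eta)\ge n^{-C}\|\eta\|^2$. Together with \eqref{eq:V} and \eqref{eq:diff} this forces $\eta=0$.
\end{proof}

\begin{lemma}\label{lem:C1}
The function $\E$ is $C^1$, and $|\nabla\E-\nabla\M|=O_*(\delta^{5/2})$ on $\Y_\Lambda$.
\end{lemma}

\begin{proof}
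Fix $y_0\in\Y_\Lambda$. For $|y-y_0|\le n^{-2}$ choose diffeomorphisms $\Phi_y$ of $\Sph^2$ with $\Phi_{y_0}=\mathrm{id}$ and $\Phi_y(\Omega(y_0))=\Omega(y)$. We take M\"obius transformations near the discs and cut them off at distance $c/n$. Then all derivatives of $\Phi_y(x)$ in $(x,y)$ up to order four are $O_*(1)$.

The functionals $u\mapsto E_y(u\circ\Phi_y^{-1})$ on $\mathcal A(\Omega(y_0))$ depend smoothly on $y$ and are $O(3)$-invariant. As $y\to y_0$, their minimizers subconverge weakly to a minimizer of $E_{y_0}$. The convergence is strong because the energies converge. Since minimizers are unique modulo $O(3)$, the envelope theorem shows that $\E$ is $C^1$.

For the estimate we use different competitors. If $u=(x,0)+\eta$ has unit length, then $2x\cdot\eta'=-|\eta|^2$. Integration by parts gives the exact formula
\begin{multline}\label{eq:exact}
E_y(u)=2|\Omega|+\int_\Omega\big(|\nabla\eta|^2-2|\eta|^2\big)+2\int_{\partial\Omega}\partial_\nu x\cdot\eta'\\
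+\Big|\int_\Omega x+\int_\Omega\eta'\Big|^2+\Big(\int_\Omega\eta_4-t\Big)^2 .
\end{multline}
Let $u$ be the normalized minimizer at $y_0$. Let $R_y(x)\in SO(3)$ rotate $x$ to $\Phi_y(x)$ along the shortest arc, and define
\[
u_y(\Phi_y(x))=(R_y(x)v(x),\varphi(x)).
\]
The deviation of $u_y$ from the position vector is $(R_y\eta',\eta_4)\circ\Phi_y^{-1}$. We know that $\|\eta\|=O_*(\delta)$ and $\int_{\partial\Omega}|\eta|=O_*(\delta^2)$. After pulling back by $\Phi_y$, every term of \eqref{eq:exact} for $E_y(u_y)$ therefore has second $y$-derivatives $O_*(\delta^2)$.

The function $y\mapsto E_y(u_y)$ touches $\E$ from above at $y_0$. In normal coordinates this gives
\[
\E(y_0+z)\le\E(y_0)+\nabla\E(y_0)\cdot z+O_*(\delta^2)|z|^2 .
\]
By Lemmas \ref{lem:J} and \ref{lem:exp} it follows that
\[
(\nabla\M-\nabla\E)(y_0)\cdot z\le O_*(\delta^3)+O_*(\delta^2)|z|^2 .
\]
Apply this to all $z$ with $|z|=\delta^{1/2}$.
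\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:red}]
Put $\mathcal R=\delta^{-2}(\E-\M)$. Substituting $\tau=\delta\sigma$, $\hat b=\delta b$ and \eqref{eq:change}, we find
\[
8\pi+\delta^2\mathcal H=\E(y)+\mathcal J(y,\tau,\hat b)-J_*(y).
\]
The map $(p,\sigma,b,h)\mapsto(y,\tau,\hat b)$ is a change of coordinates. At a critical point of $\mathcal H$, the pair $(\tau,\hat b)$ is thus the critical point from Lemma \ref{lem:J}. There $\mathcal J-J_*$ vanishes together with its $y$-derivative. Hence $\nabla\E(y)=0$ and $\E(y)=8\pi+\delta^2\mathcal H$.

Let $u$ be the normalized minimizer at $y$. Along any smooth family of competitors through $u$, the energy touches $\E$ from above, so it is stationary. Varying $t$ gives $\int_\Omega\varphi=t$.

Next move $\Omega$ and $u$ by the conformal flow of $\nabla(a\cdot x)$, where $a\in\R^3$. The Dirichlet integral does not change, so
\[
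\Big(\int_\Omega v\Big)\cdot\int_\Omega(a\cdot x)\,v=0\qquad\text{for all }a\in\R^3.
\]
As $v$ is close to $x$ in $L^2$, this gives $\int_\Omega v=0$. Both penalty terms now vanish to second order, and Lemma \ref{lem:hopf} applies.
\end{proof}

\section{Necks along parallel circles}\label{sec:circles}

We use the conformal coordinates $x=(\sech s\cos\theta,\ \sech s\sin\theta,\ \tanh s)$.

\subsection{Balanced circles}

\begin{definition}\label{def:bal}
A vector $a\in(0,\infty)^K$ is \emph{balanced} if there are $s_1<\dots<s_K$ and a positive, bounded, continuous function $\psi$ on $\R$ with
\begin{equation}\label{eq:bal}
\psi''+2\sech^2(s)\,\psi=0\quad(s\ne s_j),\qquad\psi'(s_j\pm)=\pm\tfrac12a_j\psi(s_j).
\end{equation}
It is \emph{nonresonant} if for every integer $l\ge2$ the problem
\begin{equation}\label{eq:res}
q''=(l^2-2\sech^2s)\,q\quad(s\ne s_j),\qquad q'(s_j-)-q'(s_j+)=\kappa_j\,q(s_j)
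\end{equation}
has no nonzero bounded continuous solution. Here $\kappa_j=8\sech^2(s_j)/a_j$.
\end{definition}

Balanced vectors can be found by shooting. Between the $s_j$, the function $\omega=\psi'/\psi$ solves
\[
\omega'=-\omega^2-2\sech^2s<0 .
\]
On the two unbounded intervals $\psi$ is a multiple of $\tanh s$. So $s_1<0<s_K$, and on these intervals $\omega$ equals $\omega_0(s)=1/(\sinh s\cosh s)$.

Let $a$ be near a balanced vector. Follow $\omega_0$ from $-\infty$ until it reaches $-a_1/2$; this defines $s_1(a)$. Restart the equation with the value $a_1/2$ and follow the solution until it reaches $-a_2/2$; this defines $s_2(a)$, and so on. The functions $s_j(a)$ are smooth, and $a$ is balanced exactly when
\[
\Theta(a):=\tfrac12a_K-\omega_0(s_K(a))=0 .
\]

\begin{lemma}\label{lem:trans}
At a balanced vector, $\frac d{d\lambda}\Theta(\lambda a)\big|_{\lambda=1}>0$.
\end{lemma}

\begin{proof}
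Let a dot denote this derivative. Then
\[
\dot\omega(s_j\pm)+\omega'(s_j\pm)\,\dot s_j=\pm a_j/2 .
\]
If $\dot\omega\ge0$ to the left of $s_j$, this gives $\dot s_j>0$ and then $\dot\omega(s_j+)>0$. As $\dot\omega$ solves a homogeneous linear equation, it stays positive up to $s_{j+1}$. Initially $\dot\omega=0$, so induction gives $\dot s_K>0$. Since $\omega_0'<0$, the claim follows.
\end{proof}

\begin{prop}\label{prop:nonres}
For each $K\ge2$ there is a balanced nonresonant vector in $(0,\infty)^K$.
\end{prop}

\begin{proof}
A bounded solution of \eqref{eq:res} decays exponentially and satisfies
\begin{equation}\label{eq:resid}
\int_\R\big(q'^2+(l^2-2\sech^2s)q^2\big)=\sum_j\kappa_jq(s_j)^2 .
\end{equation}
So a nonzero solution can exist only for $l$ bounded in terms of $\sum\kappa_j$. It follows that nonresonance is an open condition on balanced vectors.

\textbf{Step 1. Two circles.} Take $s_2=-s_1=S$ and $z=\tanh S$. Let $\psi=1-s\tanh s$ on $[-S,S]$, continued by a multiple of $|\tanh s|$. Then \eqref{eq:bal} holds with $a_1=a_2=2\omega_0(S)$ precisely when
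\[
1-2z^2=2Sz(1-z^2).
\]
By the intermediate value theorem this equation has a solution with $0<z^2<\frac12$. Since $S>z$, it satisfies $z^2<1-1/\sqrt2$, so $z<0.542$. In particular $\psi>0$. Here $\kappa_1=\kappa_2=4z$.

For $l\ge2$ the left side of \eqref{eq:resid} is at least
\[
\int_\R(q'^2+2q^2)\ge\sqrt2\big(1+\tanh(\sqrt2S)\big)\big(q(s_1)^2+q(s_2)^2\big).
\]
Since $\sqrt2(1+z)>4z$ for $z<0.542$, we get $q=0$.

\textbf{Step 2. Adding a circle.} Let $a\in(0,\infty)^K$ be balanced and nonresonant. Take $s_0$ very negative, and put $\varepsilon=\sech^2s_0$ and $a_0=-2\omega_0(s_0)=O(\varepsilon)$.

Restarting the shooting at $s_0$ with the value $a_0/2$ changes $\omega$ by $O(\varepsilon)$ up to a neighbourhood of $s_1$, because $\omega_0$ is integrable at $-\infty$. By Lemma \ref{lem:trans} there is $\lambda=1+o(1)$ such that $(a_0,\lambda a)$ is balanced. The numbers $s_j$ and $\kappa_j$ with $j\ge1$ converge to their old values as $\varepsilon\to0$, while
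\begin{equation}\label{eq:k0}
\kappa_0=4|\tanh s_0|=4-2\varepsilon+O(\varepsilon^2).
\end{equation}

Only boundedly many $l\ge2$ need to be considered. For such $l$, solve \eqref{eq:res} from the right, starting with the solution $e^{-ls}(l+\tanh s)$. On $(s_0,s_1)$ the result is
\[
Ae^{-ls}(l+\tanh s)+Be^{ls}(l-\tanh s).
\]
The coefficients converge as $\varepsilon\to0$. The limit of $A$ is nonzero because $a$ is nonresonant. So the logarithmic derivative at $s_0+$ is $-l+\varepsilon/(l-1)+O(\varepsilon^2)$.

The solution that is bounded at $-\infty$ is $e^{ls}(l-\tanh s)$. Its logarithmic derivative at $s_0$ is $l-\varepsilon/(l+1)+O(\varepsilon^2)$. A resonance would therefore require
\[
\kappa_0=2l-\frac{2l}{l^2-1}\,\varepsilon+O(\varepsilon^2).
\]
For $l\ge3$ this contradicts \eqref{eq:k0} at leading order. For $l=2$ it does so at order $\varepsilon$, since $\frac43\ne2$.
\end{proof}

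Fix $K$ from now on. By Lemma \ref{lem:trans} and Proposition \ref{prop:nonres} there are an open ball $U$, compactly contained in the simplex, and a smooth function $\alpha>0$ on $\overline U$ with the following property: $a=w/\alpha(w)$ is balanced and nonresonant for all $w\in\overline U$. Constants may now depend on $K$ and $U$. All limits below are uniform in $w\in\overline U$.

\subsection{The continuum problem}
Consider disjoint closed analytic curves $\gamma_j(\theta)$ in $\Sph^2$, analytic densities $\sigma_j(\theta)>0$, and a vector $\beta\in\R^3$. Put
\[
\psi(x)=-\sum_j\frac{w_j}{2\pi}\int_0^{2\pi}\sigma_j(\theta)\,G(x,\gamma_j(\theta))\,d\theta-\beta\cdot x .
\]
The continuum version of $\nabla\F_L=0$, with $L=\alpha n$ and $b=n\beta$, is
\begin{equation}\label{eq:cont}
\psi\circ\gamma_j=\alpha\sigma_j,\qquad(\nabla\psi)_++(\nabla\psi)_-=0\ \text{ on }\gamma_j,\qquad\sum_jw_j\int\sigma_j\gamma_j\,d\theta=0 .
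\end{equation}
The signs denote one-sided limits. By \eqref{eq:green}, the third equation is equivalent to
\begin{equation}\label{eq:source}
(\Delta+2)\psi=\sum_jw_j\,(\gamma_j)_*(\sigma_j\,d\theta).
\end{equation}
The function $\psi$ of Definition \ref{def:bal} therefore gives a solution, in which $\gamma_j(\theta)$ has coordinates $(s_j,\theta)$ and $\sigma_j=\psi(s_j)/\alpha$. We scale it so that $\sigma_1=1$.

A \emph{variation of mode $l$} changes $\sigma_j$, and the $s$- and $\theta$-coordinates of $\gamma_j$, at the rates
\[
\dot\sigma_j\cos l\theta,\qquad\dot s_j\cos l\theta,\qquad\dot\theta_j\sin l\theta .
\]
For $l=0$ it also changes $\beta_3$, and for $l=1$ it also changes $\beta_1$.

\begin{lemma}\label{lem:kernel}
Consider the linearization of \eqref{eq:cont} at this solution.
\begin{enumerate}
\item In mode $0$, with $\sigma_1$ fixed and $\alpha$ allowed to vary, its kernel is trivial.
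\item In mode $1$ its kernel is spanned by the rotation about the $x_2$-axis, for which $\dot s_1\ne0$.
\item In each mode $l\ge2$ its kernel is trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A kernel element solves the linearization of \eqref{eq:bal} with $\dot a=-(\dot\alpha/\alpha)a$. Hence $d\Theta(\dot a)=0$, and $\dot\alpha=0$ by Lemma \ref{lem:trans}. The shooting procedure now gives $\dot s_j=0$ and $\dot\omega=0$, so $\dot\psi$ is a multiple of $\psi$. As $\dot\sigma_1=0$, we get $\dot\psi=0$. Then all $\dot\sigma_j$ and $\dot\beta_3$ vanish.

(2), (3) Let $l\ge1$. The tangential part of the second equation says that $\psi\circ\gamma_j$ is constant. Its variation of mode $l$ therefore vanishes, and $\dot\sigma_j=0$.

Away from the circles, the variation of $\psi$ has the form $f(s)\cos l\theta$. Here $f$ is bounded and solves $f''=(l^2-2\sech^2s)f$. The vanishing of the variation of $\psi\circ\gamma_j$, and the normal part of the second equation, give
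\begin{align*}
f(s_j\pm)&=-\psi'(s_j\pm)\,\dot s_j=\mp\tfrac12a_j\psi(s_j)\,\dot s_j,\\
f'(s_j+)+f'(s_j-)&=-\big(\psi''(s_j+)+\psi''(s_j-)\big)\dot s_j=4\sech^2(s_j)\,\psi(s_j)\,\dot s_j .
\end{align*}
Put $q=\pm f$, with alternating signs on the successive intervals. These relations say that $q$ is continuous and solves \eqref{eq:res}.

If $q=0$, then all $\dot s_j$ vanish. The linearization of \eqref{eq:source} then gives $l\dot\theta_j=0$, and finally $\dot\beta=0$. So the kernel injects into the space of bounded solutions of \eqref{eq:res}. This space is trivial for $l\ge2$. For $l=1$ it has dimension at most one, and the rotation belongs to the kernel. The rotation changes $s$ at the rate $\pm\cosh s\cos\theta$.
\end{proof}

\subsection{The discrete problem}
Let $m\in\mathbb N^K$, $n=\sum m_j$ and $w=m/n\in U$. We label the necks by pairs $(j,k)$ with $k\in\mathbb Z/m_j\mathbb Z$. In a \emph{ring configuration}, $p_{j,k}$ has coordinates $(s_j,2\pi k/m_j)$, the number $\sigma_{j,k}=\sigma_j$ does not depend on $k$, and $b=(0,0,b_3)$.

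Near a ring configuration we use the coordinates $(s_{j,k},\theta_{j,k},\sigma_{j,k},b)$. Let $\mathcal S$ be the affine subspace of configurations that are invariant under the reflection $\theta\mapsto-\theta$, $k\mapsto-k$, and satisfy
\begin{equation}\label{eq:slice}
\sum_ks_{1,k}\cos(2\pi k/m_1)=0 .
\end{equation}

\begin{prop}\label{prop:disc}
For large $n$ there are $L=(\alpha(w)+o(1))n$ and a ring configuration $z_0$, whose parameters $s_j,\sigma_j,b_3/n$ are within $o(1)$ of the continuum solution, such that
\[
|\nabla\F_L(z_0)|\le e^{-cn},\qquad\F_L(z_0)=\tfrac12\sum_jm_j\sigma_j^2 .
\]
The Hessian of $\F_L|_{\mathcal S}$ at $z_0$ has an inverse of norm $O_*(1)$.
\end{prop}

\begin{proof}
\textbf{Step 1. The continuum limit.} Write $U_i(x)=\sum_{k\ne i}\sigma_kG(x,p_k)+b\cdot x$. Then
\begin{gather*}
\partial_{\sigma_i}\F_L=2U_i(p_i)+2\sigma_i\Big(L+\log\frac{\sqrt8}{\sigma_i}-\frac12\Big),\\
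\partial_{p_i}\F_L=2\sigma_i\nabla U_i(p_i),\qquad\partial_b\F_L=2\sum_i\sigma_ip_i .
\end{gather*}
Take a fixed finite-dimensional analytic family of data $(\gamma_j,\sigma_j,\beta,\alpha)$. Sample it at the angles $2\pi k/m_j$, and put $L=\alpha n$, $b=n\beta$. We claim that the three expressions, divided by $n$, converge to the expressions in \eqref{eq:cont}, up to nonzero factors. The convergence is $C^1$ in the parameters of the family.

Only the interaction of a curve with itself needs comment. Along one curve, $G(\gamma(\theta),\gamma(\theta'))$ and its gradient in the first argument have the form
\[
A(\theta)\cot\frac{\theta-\theta'}2+B(\theta,\theta')\log\Big|\sin\frac{\theta-\theta'}2\Big|+C(\theta,\theta'),
\]
with coefficients that are smooth in all variables and parameters. The first term cancels exactly in the sum. The other two give convergent Riemann sums, also after differentiation in the parameters. Finally, the principal value of the gradient of a single layer potential is the mean of its one-sided limits. This proves the claim.

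\textbf{Step 2. The ring configuration.} Restrict $\F_L$ to ring configurations. After division by $n^2$, its $2K+1$ critical point equations converge in $C^1$ to the rotationally symmetric case of \eqref{eq:cont}. Fix $\sigma_1=1$, and regard $L/n$, $\sigma_2,\dots,\sigma_K$, $s_1,\dots,s_K$ and $b_3/n$ as the unknowns. By Lemma \ref{lem:kernel}(1) and the inverse function theorem there is a solution $(L,z_0)$, at which the Jacobian has a bounded inverse.

We have the scaling identity
\begin{equation}\label{eq:scale}
\F_L(p,e^\varepsilon\sigma,e^\varepsilon b)=e^{2\varepsilon}\F_{L-\varepsilon}(p,\sigma,b).
\end{equation}
Differentiating it at $z_0$ gives $2\F_L(z_0)=\sum m_j\sigma_j^2$. It also shows that, among ring configurations, the Hessian maps the scaling direction to $-\partial_L\nabla\F_L$. Since $\sigma_1\ne0$, the Hessian at fixed $L$ on ring configurations has an inverse of norm $O_*(1)$.

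The interaction of a ring with itself is exactly invariant under rotation by $2\pi/m_j$ and under reflection. Its interaction with another ring is a trapezoidal sum of an analytic periodic function. Up to $O(e^{-cn})$, that sum can be replaced by the corresponding integral. Hence the $\theta$-components of $\nabla\F_L(z_0)$ are $O(e^{-cn})$, and the $s$- and $\sigma$-components differ by $O(e^{-cn})$ from their averages over each ring. These averages vanish, as does $\partial_b\F_L$. The gradient estimate follows.

\textbf{Step 3. Splitting into modes.} Let $H$ be the Hessian at $z_0$. By discrete Fourier expansion on each ring, the reflection invariant variations split orthogonally into modes $l\ge0$. The $j$-th ring takes part in the modes $l\le m_j/2$.

The terms that involve only one ring, or one ring and $b$, do not couple different modes. Now consider the terms that involve two rings. Those with both derivatives at the same neck have coefficients that are constant along the ring, up to $O(e^{-cn})$. The remaining ones have analytic kernels depending on $\theta-\theta'$. They couple different modes only through Fourier coefficients of order at least $\frac12\min m_j$.

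So $H$ is block diagonal up to an error of norm $O(e^{-cn})$. It suffices to bound the inverse of each block. Mode $0$ was treated in Step 2.

\textbf{Step 4. High modes.} Let $l_0$ be a large constant. Consider a variation $(\dot\sigma,\dot s,\dot\theta)$ containing only modes $l\ge l_0$, and write $\dot p=(\dot s,\dot\theta)$. With $\zeta=s+i\theta$, formula \eqref{eq:G} gives
\[
G=-\log\Big|\sinh\frac{\zeta-\zeta'}2\Big|+\tfrac12(1-x\cdot x')\log(1-x\cdot x')+\text{smooth}.
\]
The middle term has bounded first derivatives and logarithmic second derivatives. Its contribution to $H$ has norm $O(n)$. The same holds for the smooth part, for the interactions between different rings, and for the term containing $b$.

Recall that $\sum_{k=1}^{M-1}\sin^2(\pi lk/M)/\sin^2(\pi k/M)=l(M-l)$ for $0\le l\le M$. The position block is therefore
\[
H_{pp}=\sum_j\sigma_j^2\sum_ll(m_j-l)\big(|\dot\theta^{(j,l)}|^2-|\dot s^{(j,l)}|^2\big)+O(n)|\dot p|^2 .
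\]
Here the superscript denotes the component of mode $l$ on the $j$-th ring. The mixed block $H_{\sigma p}$ has norm $O(n)$, since its only singular part is the discrete cotangent matrix, whose norm is at most $m_j$.

On the union of the circles, $G$ can be approximated in $L^1$ by trigonometric polynomials in $\theta-\theta'$. The same holds for the discrete $L^1$ norms when $n$ is large. Polynomials of degree below $l_0$ annihilate the high modes. So for large $l_0$ and $n$ the diagonal term $2L+O(1)$ dominates, and $H_{\sigma\sigma}\ge L|\dot\sigma|^2$. Altogether,
\[
H\big((\dot\sigma,\dot s,\dot\theta),(\dot\sigma,-\dot s,\dot\theta)\big)\ge L|\dot\sigma|^2+(cl_0-C)n|\dot p|^2-Cn|\dot\sigma||\dot p| ,
\]
where $c$ and $C$ do not depend on $l_0$. We fix $l_0$ so large that the right side is at least $cn(|\dot\sigma|^2+|\dot p|^2)$. This bounds the inverse on the high modes.

\textbf{Step 5. Low modes.} Let $1\le l<l_0$. Use as coordinates the amplitudes $\dot\sigma_j,\dot s_j,\dot\theta_j$, together with $\dot b_1/n$ if $l=1$. By Step 1, $n^{-2}$ times the block of mode $l$ converges to a symmetric matrix whose kernel is described in Lemma \ref{lem:kernel}.

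For $l\ge2$ this matrix is invertible. For $l=1$, condition \eqref{eq:slice} restricts it to $\{\dot s_1=0\}$. This subspace is a complement of the kernel, so the restricted form is nondegenerate.
\end{proof}

\subsection{Proof of Theorems \ref{thm:exist} and \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Take $L$ and $z_0$ from Proposition \ref{prop:disc}. There is $\Lambda$, independent of $n$, such that $L\in[n/\Lambda,\Lambda n]$ and \eqref{eq:change} maps the ball of radius $n^{-2}$ about $Z_0=(z_0,h=0)$ into $\Y_\Lambda$.

Let $\mathcal S'$ be the product of $\mathcal S$ with the space of reflection invariant $h$. Let $T$ be the Hessian of $(\mathcal H-\mathcal R)|_{\mathcal S'}$ at $Z_0$. It has no entries that mix $h$ with the other variables, and its $h$-block is uniformly negative definite. So $\|T^{-1}\|=O_*(1)$.

The third derivatives of $\mathcal H-\mathcal R$ are $O_*(1)$. By Propositions \ref{prop:red} and \ref{prop:disc}, the continuous map
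\[
Z\mapsto Z-T^{-1}\nabla(\mathcal H|_{\mathcal S'})(Z)
\]
thus sends the ball of radius $r\le n^{-3}$ about $Z_0$ into the ball of radius $n^C(e^{-cn}+r^2)$. Take $r=e^{-cn/2}$. Brouwer's theorem gives a critical point $Z$ of $\mathcal H|_{\mathcal S'}$ in this ball.

Rotations about the $x_2$-axis preserve $\mathcal H$ and preserve reflection invariance. Near $Z_0$ their orbits are transversal to \eqref{eq:slice}. Hence $Z$ is critical among all reflection invariant configurations. Since $\mathcal H$ is invariant under the reflection, its gradient at $Z$ is reflection invariant, and therefore zero.

Proposition \ref{prop:red} now gives a nonconstant weakly conformal harmonic map from the double of $\Omega(y)$ to $\Sph^3$. Its area is
\[
8\pi+\delta^2\mathcal H(Z)=8\pi-\delta^2\Big(\pi\sum_jm_j\sigma_j^2+o(1)\Big)<8\pi .
\]
By (F2) it is an embedding. Its image $\Sigma_m$ has genus $n-1$.
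\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $\Omega_m$ for the domain whose double is $\Sigma_m$. We claim that for large $n$, the domains $\Omega_m$ and $\Omega_{m'}$ can be M\"obius equivalent only if $m'$ is a permutation of $m$.

Suppose not. Then there are counterexamples $T_n(\Omega_m)=\Omega_{m'}$ with $n\to\infty$, and we may assume that $m/n$ and $m'/n$ converge. A divergent sequence of M\"obius transformations eventually maps the complement of an arbitrarily small cap into an arbitrarily small cap. This is impossible here, because a small cap meets fewer than a third of the discs of either domain. So a subsequence of $T_n$ converges.

The limit maps the $K$ disjoint limit circles of one family onto those of the other. For large $n$, the map $T_n$ therefore takes each ring of discs onto a ring of discs. This proves the claim.

Now put $n=g+1$. At least $c\,g^{K-1}$ vectors $m$ satisfy the hypotheses of Theorem \ref{thm:exist}. Fix a Riemann surface $\Sigma$. Each $m$ for which $\Sigma_m$ is conformally diffeomorphic to $\Sigma$ gives an anticonformal involution of $\Sigma$ with quotient $\overline{\Omega_m}$. By (F3) there are at most $168g$ such involutions, and each determines $\Omega_m$ up to M\"obius transformations.

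So at most $168g\,K!$ vectors $m$ give the same conformal type. This leaves at least $c_K\,g^{K-2}$ conformal types for all large $g$. The stereographic images of surfaces of different conformal types are M\"obius inequivalent Willmore surfaces with $\W<8\pi$. Choosing $K>p+2$ proves the theorem.
\end{proof}

\section{An application: minimizers with prescribed conformal class}\label{sec:app}

For a closed Riemann surface $\Sigma$ and $d\ge3$ put
\[
M_d(\Sigma)=\inf\{\W(f): f\colon\Sigma\to\R^d\text{ is a conformal immersion}\}.
\]
Kuwert and Sch\"atzle \cite{KS4} showed that $M_3(\Sigma)$ is attained whenever it is less than $8\pi$. In \cite{DMSS} this hypothesis is verified for all rectangular tori. For the conformal classes constructed above we can identify a minimizer.

\begin{theorem}\label{thm:min}
For large $n$, the first nonzero Laplace eigenvalue of $\Sigma_m$ is $2$, with multiplicity four. For every $d\ge3$ the infimum $M_d(\Sigma_m)$ equals the area of $\Sigma_m$, and it is attained by the stereographic image of $\Sigma_m$.
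\end{theorem}

\begin{proof}
Let $u=(v,\varphi)$ be the embedding. Here $\mu=0$ in \eqref{eq:EL}, so the induced area element on $\Omega$ is $V/2$ times the round one. We split the eigenfunctions into even and odd ones with respect to the involution of the double. Within each class, the form
\[
P(f)=\int_\Omega\big(|\nabla f|^2-Vf^2\big)
\]
is nonpositive on the span of the eigenfunctions with eigenvalue at most $2$.

By Lemma \ref{lem:Q}(1) and \eqref{eq:V}, $P$ is positive definite on the reduced functions with $\int_\Omega f=0$. This subspace of $H^1(\Omega)$ has codimension four. Hence $1,v_1,v_2,v_3$ span all even eigenfunctions with eigenvalue at most $2$.

By Lemma \ref{lem:Q}(2) and \eqref{eq:V}, $P$ is positive definite on $\{f\in H_0^1(\Omega):\int_\Omega f=0\}$. We also have $\int_\Omega\varphi=t\ne0$. Hence $\varphi$ spans all odd eigenfunctions with eigenvalue at most $2$. This proves the first statement.

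Li and Yau \cite{LY} proved that every conformal immersion $f$ of a closed Riemannian surface into $\R^d$ satisfies $\W(f)\ge\frac12\lambda_1\cdot\mathrm{Area}$. With $\lambda_1=2$ this gives the second statement.
\end{proof}

\begin{cor}
For every $p>0$ and all sufficiently large $g$, there are at least $g^p$ conformal classes $\Sigma$ of genus $g$ with the following properties. The infimum $M_d(\Sigma)$ is less than $8\pi$, it does not depend on $d\ge3$, and it is attained by an embedded stationary point of the Willmore flow in $\R^3$.
\end{cor}

\begin{proof}
Combine Theorem \ref{thm:min} with the count in the proof of Theorem \ref{thm:main}.
\end{proof}

\end{document}
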